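\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\mass}[1]{\langle #1 \rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\bG}{\overline{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[The generalized Geroch conjecture]{The generalized Geroch conjecture\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
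Put any Riemannian metric on the $n$-dimensional torus, and fix a radius $r$. Must some ball of radius $r$ in the universal cover have at least Euclidean volume? The generalized Geroch conjecture of Gromov says that it must. We prove the conjecture, with the exact constant and for every radius, in all sufficiently large dimensions. The proof applies to every enlargeable manifold, and it shows that equality at a single radius forces the metric to be flat.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a closed, connected Riemannian manifold of dimension $n$, and $\tM$ is its universal cover. We write $V_r(\tM)$ for the largest volume of a ball of radius $r$ in $\tM$, and $\omega_n$ for the volume of the unit ball in $\R^n$. Following Gromov and Lawson~\cite{gl83}, but with no spin condition, we call $M$ \textbf{\textit{enlargeable}} if for every $\varepsilon>0$ some oriented covering of $M$ has a smooth $\varepsilon$-Lipschitz map to $S^n$ that is constant outside a compact set and has nonzero degree. This property does not depend on the metric. It holds for tori, for hyperbolic manifolds, and for all manifolds that admit a metric of nonpositive curvature. It is inherited by products, and by any manifold that maps with nonzero degree to an enlargeable one. Our result is the following.

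\begin{theorem}[Main theorem]\label{thm:main}
There exists $n_0$ such that if $M$ is an enlargeable Riemannian manifold of dimension $n\geq n_0$, then for every $r>0$ we have
\[V_r(\tM)\geq\omega_nr^n.\]
If equality holds for one value of $r$, then $M$ is flat.
\end{theorem}

This settles the following conjecture in all but finitely many dimensions. It goes back to Gromov~\cite{gromov86}, and its name is from Guth's survey~\cite{guth10}.

\begin{conjecture}[Generalized Geroch conjecture]\label{conj:geroch}
For every Riemannian metric on $M=T^n$ and every $r>0$, we have $V_r(\tM)\geq\omega_nr^n$.
\end{conjecture}

Both limiting cases of the conjecture are well-known theorems. As $r\to0$, it says that the torus has no metric of positive scalar curvature, which is due to Schoen and Yau~\cite{sy79} in low dimensions and to Gromov and Lawson~\cite{gl80} in general. As $r\to\infty$, it becomes the asymptotic volume theorem of Burago and Ivanov~\cite{bi95}. For a fixed radius, Guth proved the inequality up to a dimensional factor.

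\begin{theorem}[\cite{guth11}]\label{thm:guth}
For each $n$ there is $c_n>0$ such that every closed aspherical Riemannian $n$-manifold satisfies $V_r(\tM)\geq c_nr^n$ for all $r>0$.
\end{theorem}

The closest predecessor of Theorem~\ref{thm:main} is the recent solution of the two-dimensional case, presented by Chodosh and Vikman.

\begin{theorem}[\cite{cv26}]\label{thm:cv}
Every Riemannian metric on $M=T^2$ satisfies $V_r(\tM)\geq\pi r^2$ for all $r>0$, with equality only if it is flat.
\end{theorem}

Conjecture~\ref{conj:geroch} has a hyperbolic companion~\cite[Conjecture 2]{guth11}: a metric of less than hyperbolic volume on a hyperbolic manifold should satisfy $V_r(\tM)>V_r(\mathbb{H}^n)$ for all $r$. The case $n=2$ is also in~\cite{cv26}. In higher dimensions, Sabourau~\cite{sabourau22}, Alpert~\cite{alpert24}, and Zhang~\cite{zhang26} obtained the comparison for $r\geq1$ under successively weaker smallness assumptions on the volume. Like Theorem~\ref{thm:guth}, these results give up a dimensional constant. The difficulty in Theorem~\ref{thm:main} is that nothing may be given up.

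We record two consequences. The first is the Riemannian form of Minkowski's bound for the shortest vector of a lattice. The second is a sharp inequality valid in every dimension.

\begin{corollary}
Let $M$ be an enlargeable Riemannian $n$-manifold.
\begin{enumerate}[(a)]
\item If $n\geq n_0$, then $\Vol M\geq\omega_n(\frac12\sys M)^n$, where $\sys M$ is the length of a shortest noncontractible loop.
\item For every positive integer $j\geq n_0-n$ and every $r>0$, some $x\in\tM$ satisfies
\[\int_{B(x,r)}\bigl(r^2-d(x,y)^2\bigr)^{j/2}\,d\!\Vol(y)\geq\frac{\omega_{n+j}}{\omega_j}\,r^{n+j}.\]
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), open balls of radius $\frac12\sys M$ in $\tM$ project injectively to $M$. For (b), apply Theorem~\ref{thm:main} to the product of $M$ with a flat $j$-torus.
\end{proof}

In Section~\ref{sec:overview} we outline the argument and identify the sources of its ideas. Section~\ref{sec:weight} constructs a weight that satisfies a sharp isoperimetric inequality, and Sections~\ref{sec:gauss} and~\ref{sec:window} draw two consequences from it. The proof of Theorem~\ref{thm:main} is in Section~\ref{sec:main}, and Section~\ref{sec:open} lists what is left open.

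\section{Relationship with earlier proofs}\label{sec:overview}

The proof of Theorem~\ref{thm:cv} uses uniformization twice. The conformal factor supplies a measure against which to average the volumes of balls, and the flat metric supplies straight lines along which to compute. In higher dimensions we have a substitute for the measure, but none for the lines. Suppose that $V_1(\tM)\leq\omega_n$. The argument has three parts.

\begin{enumerate}
\item We find a weight $a\geq0$ on $M$ such that, after the metric is multiplied by $a^{2/(n-1)}$, the universal cover satisfies the Euclidean isoperimetric inequality (Lemma~\ref{lem:weight}). From $a$ we define two numbers $\delta,\cY\geq0$, which both vanish only if $M$ is flat.
\item We compare the integrals of $a$ against two kernels: the unit ball, and a Gaussian whose mass lies near radius $1-L/\sqrt n$, where $L$ is a large constant. The isoperimetric inequality, applied to concentric balls, shows that the mean ratio of the second integral to the first is at most $1+o(1)\delta-\cY/2$ as $n\to\infty$ (Lemma~\ref{lem:window}).
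\item We let the Gaussian grow from a point, and we obtain a lower bound for the same ratio (Theorem~\ref{thm:estimate}). For large $n$ the two bounds are compatible only if $\delta=\cY=0$.
\end{enumerate}

The hypothesis says nothing about radii greater than $1$, so the Gaussian has to be truncated. It is not enough for the truncation error to be small, because $\delta$ and $\cY$ may be smaller still. The main work is to bound that error by a small multiple of $\delta+\cY$.

Part (1) descends through hypersurfaces, as in Schoen and Yau~\cite{sy79}, Guth~\cite{guth10b}, and Papasoglu~\cite{papasoglu20}. Our hypersurfaces are fixed points of a thresholding map of the kind introduced in~\cite{mbo94}. The inequality passed from one dimension to the next is the one in Gromov's proof of the isoperimetric inequality by the Knothe map~\cite{knothe57,ms86}. Part (3) uses a weighted version of a logarithmic Sobolev inequality of Gentil~\cite{gentil03}; testing such inequalities on Gaussians to estimate volume appears in~\cite{bcl97}. It also uses Sinkhorn's rescaling of a kernel~\cite{sinkhorn64}, in the unbalanced form of~\cite{cpsv18}. A step in which the two variables of the kernel are exchanged plays the role that reversal of geodesics plays in~\cite{cv26}. We prove all the versions that we need.

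\section{Isoperimetric weights}\label{sec:weight}

\begin{lemma}\label{lem:weight}
Let $M$ be enlargeable, with $n\geq2$. There is a nonzero function $a\geq0$ in $L^{n/(n-1)}(M)$ such that every compactly supported Lipschitz function $f\geq0$ on $\tM$ satisfies
\[\int_{\tM}a\abs{\nabla f}\,d\!\Vol\geq n\omega_n^{1/n}\left(\int_{\tM}(af)^{\frac n{n-1}}\,d\!\Vol\right)^{\frac{n-1}n}.\]
\end{lemma}

We slice in the polyhedral category, so that no regularity theory is needed. Let $\Sigma$ be a finite complex of convex cells of dimension at most $m$, with a smooth Riemannian metric on each closed cell. A \textbf{\textit{test family}} on $\Sigma$ is a finite list of pairs $(f_j,q_j)$ of nonnegative functions with the following properties. The $f_j$ are continuous and affine on cells, and $\sum_jf_j\leq1$. Each $q_j$ consists of one continuous function on each closed $m$-cell, and $\int_\Sigma q_j<1$ for $m$-dimensional measure. The \textbf{\textit{defect}} of the family is the function
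\[D=\sum_j\left(\abs{\nabla f_j}-mf_j(\omega_mq_j)^{1/m}\right)\]
on the open $m$-cells. For $m=0$ we use counting measure and set $D=0$.

\begin{lemma}\label{lem:slice}
Suppose that $m\geq1$, that $\Sigma$ has a test family with defect $D$, and that $h$ is continuous and affine on cells. Then there is a continuous function $S$, affine on cells and nonzero at the vertices, such that $\abs{S+h}\leq2$ and the $(m-1)$-dimensional complex $\Sigma'=\{S=0\}$ has a test family with defect
\[D'\leq D+\abs{\nabla h}.\]
\end{lemma}

\begin{proof}
Let $\Theta(t)$ be the fraction of the unit ball of $\R^m$ on which the first coordinate is less than $t$. Thus $\Theta'(t)=\frac{\omega_{m-1}}{\omega_m}(1-t^2)^{(m-1)/2}$ on $(-1,1)$. Choose $\varepsilon>0$ and $\lambda>1$ with $\varepsilon+\lambda^2\int q_j<1$ for all $j$. For $c\in(0,1)$ and a vector $\tau$ with entries $\tau_j\in[-1,1]$, put
\[S_{c,\tau}=c-h+\sum_j\tau_jf_j,\qquad \Psi_c(\tau)_j=\Theta^{-1}\left(\varepsilon+\lambda^2\int_{\{S_{c,\tau}>0\}}q_j\right).\]
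The map $\Psi_c$ sends the cube into its interior and preserves the coordinatewise order. By Tarski's theorem~\cite{tarski55}, it has a fixed point $\tau(c)$ that lies below every $\tau$ with $\Psi_c(\tau)\leq\tau$. In particular $\tau(c)$ is nondecreasing in $c$, so the value of $S_{c,\tau(c)}$ at each vertex is strictly increasing in $c$. Fix $c$ such that none of these values is zero, and write $\tau=\tau(c)$ and $S=S_{c,\tau}$.

The set $\Sigma'$ is transverse to every cell. Hence $\Psi_c$ is differentiable at $\tau$, with nonnegative Jacobian matrix
\[P_{jl}=\frac{\lambda^2}{\Theta'(\tau_j)}\int_{\Sigma'}\frac{q_jf_l}{\abs{\nabla S}}.\]
We claim that the spectral radius of $P$ is at most $1$. If not, the Perron--Frobenius theorem gives an eigenvector $z\geq0$ with eigenvalue greater than $1$. Then $\Psi_c(\tau-tz)\leq\tau-tz$ for small $t>0$. This follows from differentiability in the coordinates with $z_j>0$, and from monotonicity in the others. It contradicts the choice of $\tau$.

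The vector $Z=\sum_{i\geq0}\lambda^{-i}P^i(1,\ldots,1)$ is therefore finite and positive, and $PZ\leq\lambda Z$. On $\Sigma'$ define
\[\psi=\frac{\sum_lZ_lf_l}{\abs{\nabla S}},\qquad r_j=\sqrt{1-\tau_j^2},\qquad f_j'=r_jf_j,\qquad q_j'=\frac{q_j\psi}{\Theta'(\tau_j)Z_j}.\]
We have $\int_{\Sigma'}q_j'\leq1/\lambda$, so this is a test family.

Where $\psi=0$, all the $f_j$ vanish and $D'\leq D$. Where $\psi>0$ and $m\geq2$, we have $\omega_mq_j=(Z_j/\psi)\,r_j^{m-1}\omega_{m-1}q_j'$, and the arithmetic-geometric mean inequality gives
\[m(\omega_mq_j)^{1/m}\leq\frac{Z_j}\psi+(m-1)r_j(\omega_{m-1}q_j')^{1/(m-1)}.\]
For $m=1$ this holds without the last term, because $q_j'<1$. With $\nu=\nabla S/\abs{\nabla S}$, we also have
\[\sum_jf_j\frac{Z_j}\psi=\abs{\nabla S}\leq\sum_j\tau_j\partial_\nu f_j+\abs{\nabla h},\qquad \tau_j\partial_\nu f_j+r_j\abs{\nabla^{\Sigma'}f_j}\leq\abs{\nabla f_j}.\]
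Multiplying the mean inequality by $f_j$, summing over $j$, and using these two bounds gives $D'\leq D+\abs{\nabla h}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weight}]
Consider pairs $(f,q)$ of nonnegative, compactly supported functions on $\tM$, with $f$ smooth, $q$ continuous, and $\int q<1$. Summing $\abs{\nabla f}-nf(\omega_nq)^{1/n}$ over the fibers of $\tM\to M$ gives a continuous function on $M$. We claim that no finite sum of such functions is negative everywhere.

Suppose that some finite sum is at most $-c_0<0$. After scaling, we may assume that the deck translates of all the functions $f$ involved add up to at most $1$. Take a covering $\widehat M=\Gamma'\backslash\tM$ with an $\varepsilon$-Lipschitz map to $S^n$ as in the definition of enlargeability. For each pair and each coset $\Gamma'\gamma$, translate the pair by $\gamma$ and sum its two functions over the fibers of $\tM\to\widehat M$. This gives a locally finite family $(f_j,q_j)$ on $\widehat M$ with $\sum f_j\leq1$ and $\int q_j<1$. Its defect is at most $-c_0$, because $\abs{\nabla f}$ is subadditive and $fq^{1/n}$ is superadditive.

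Stereographic projection gives a proper map $h=(h_1,\ldots,h_n)$ of nonzero degree from an open subset of $\widehat M$ to $\R^n$. Let $\Sigma_n=\{\abs h\leq t\}$, where $t\in(3n,4n)$ is a regular value of $\abs h$. If $\varepsilon$ is small, then $\abs{\nabla h_i}<c_0/2n$ on $\Sigma_n$. Triangulate $\Sigma_n$ smoothly, subdivide finely into simplices of bounded shape, and replace the $f_j$ and $h_i$ by their affine interpolants. The interpolants converge in $C^1$ on the simplices, uniformly. So we obtain a test family with defect less than $-c_0/2$, and we still have $\abs{\nabla h_i}<c_0/2n$ on $\Sigma_n$ and $\abs h>3n$ on $\partial\Sigma_n$.

Apply Lemma~\ref{lem:slice} successively with $h_n,\ldots,h_1$, obtaining $\Sigma_{i-1}=\{S_i=0\}\subset\Sigma_i$. The defect on $\Sigma_0$ is both zero and negative, so $\Sigma_0$ is empty. On the other hand, each $S_i$ extends continuously to $\Sigma_n$ with $\abs{S_i+h_i}\leq2$. The map $(S_1,\ldots,S_n)$ has the same nonzero degree over the origin as $-h$. It therefore has a zero, which lies in $\Sigma_0$. This proves the claim.

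The finite sums form a convex cone in $C(M)$ that misses the open cone of negative functions. By the Hahn--Banach theorem there is a probability measure $\mu$ on $M$ whose lift satisfies
\[\int\abs{\nabla f}\,d\mu\geq n\int f(\omega_nq)^{1/n}\,d\mu\]
for every pair. Taking $f=1$ on a given ball shows that integration against $\mu$ is bounded for the $L^n$ norm on continuous functions supported in that ball. So $\mu$ has a density $a\in L^{n/(n-1)}(M)$. The supremum over $q$ gives the desired inequality for smooth $f$, and smoothing extends it to Lipschitz $f$.
\end{proof}

\section{Truncated Gaussians}\label{sec:gauss}

From now on $M$ is enlargeable and $n\geq100$. We write $dx$ for Riemannian volume \emph{divided by} $\omega_n$, and we scale the weight so that $\int_Ma\,dx=1$. Lemma~\ref{lem:weight} becomes
\begin{equation}\label{eq:sobolev}
\int_{\tM}a\abs{\nabla f}\,dx\geq n\left(\int_{\tM}(af)^{\frac n{n-1}}\,dx\right)^{\frac{n-1}n}.
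\end{equation}
For a function $f$ on $M$ we put $\E f=\int_Mfa\,dx$.

A \textbf{\textit{kernel}} is a bounded function $J(\rho)$ on $[0,1)$, extended by zero. It has a Euclidean mass, and it acts on functions on $M$ through their lifts:
\[\mass J=n\int_0^1J(\rho)\rho^{n-1}\,d\rho,\qquad (Jf)(x)=\int_{\tM}J(d(x,y))f(y)\,dy.\]
Double integrals are taken over $(\tM\times\tM)/\pi_1(M)$. Exchanging the variables preserves the measure, so $\int_Mf_1\,Jf_2=\int_Mf_2\,Jf_1$. We use the following kernels of mass $1$:
\[K_\sigma=\sigma^{-n}\mathbf 1_{\rho<\sigma}\quad(0<\sigma\leq1),\qquad H=\frac{n+2}2(1-\rho^2)=\int_0^1(n+2)\sigma^{n+1}K_\sigma\,d\sigma.\]

For $s\in(0,1)$, put
\[T=\frac n{s^2},\qquad z=\sqrt T-\sqrt n,\qquad \phi(\rho)=\frac{(T/2)^{n/2}}{\Gamma(\frac n2+1)}e^{-T\rho^2/2},\qquad\kappa=\phi(1).\]
The Gaussian $\phi$ has mass $1$ on $\R^n$, concentrated near radius $s$. We truncate it in two ways:
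\[k=\phi-\kappa,\qquad G=k-\eta H,\qquad\text{where }\eta=\frac{\kappa T}{n+2}.\]
We also put $k^*=-\rho k'-nk$ and $\bG=G/\mass G$. With $t=\kappa/\phi\in(0,1]$ we have $G=\phi\,(1-t+t\log t)$, and so
\begin{equation}\label{eq:G}
G'=-T\rho k,\qquad G\geq\frac{k^2}{2\phi}.
\end{equation}
The reason for this truncation is that its error involves only the two fixed kernels $K_1$ and $H$. Indeed, differentiating in $s$ gives
\begin{equation}\label{eq:flow}
s\,\partial_sG=k^*-T\kappa K_1-N\eta H,\qquad\text{where }N=T-n-2.
\end{equation}
Since $\mass{k^*}=0$, it follows that $s\,\partial_s\mass G=-w$, where $w=T\kappa+N\eta$.

Stirling's formula and the inequality $\log t\leq2(\sqrt t-1)$ give $\rho^n\phi(\rho)\leq n^{-1/2}$ and $\kappa\leq n^{-1/2}e^{-z^2/2}$. For $z\geq1$ we conclude that
\begin{equation}\label{eq:sizes}
N\geq\sqrt n,\quad N\eta\leq12z^4e^{-z^2/2},\quad w\leq16\sqrt n\,z^4e^{-z^2/2},\quad \abs{ds}\leq\frac{\abs{ds}}s\leq\frac{\abs{dz}}{\sqrt n}.
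\end{equation}
Because $\mass G\to1$ as $s\to0$, there is an absolute constant $L_0\geq1$ such that $\frac12\leq\mass G\leq1$ whenever $z\geq L_0$.

For a kernel $J\geq0$ and a function $f\geq0$, define
\[\Ent_Jf=J(f\log f)-Jf\cdot\log\frac{Jf}{\mass J}.\]

\begin{lemma}\label{lem:entropy}
Let $b$ be a positive Lipschitz function on $M$, and let $\xi=\nabla\log b$. For every $x$, writing $G$ for $G(d(x,y))$, we have
\[k^*(ab)(x)+\frac1T\int_{\tM}ab\left(\nabla_yG\cdot\xi+G\abs\xi^2\right)dy\geq\Ent_k(ab)(x).\]
\end{lemma}

\begin{proof}
Let $\rho=d(x,\cdot)$ and $Z=k(ab)(x)$. If $Z=0$ then both sides vanish, so assume $Z>0$. Put $F=b\,k(\rho)/Z$ and $k_0=k/\mass k$. The functions
\[\alpha(l)=\int_{\{F>l\}}a\,dy\quad(l>0),\qquad\alpha_0(l)=\bigl(k_0^{-1}(l)\bigr)^n\quad(0<l\leq k_0(0))\]
both have integral $1$. Define $j(l)$ by $\int_0^{j(l)}\alpha_0=\int_0^l\alpha$, and let $\varrho(l)=k_0^{-1}(j(l))$. The function $j$ is absolutely continuous and is comparable to $l$ near $0$. It satisfies $j'=\alpha/\varrho^n$ for almost every $l$ with $\alpha(l)>0$.

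Let $P(l)=-\frac d{dl}\int_{\{F>l\}}a\abs{\nabla F}$ and $e(l)=\alpha(l)^{-1}\int_{\{F>l\}}a\log a$. Apply \eqref{eq:sobolev} to $\min((F-l)_+/\varepsilon,1)$, let $\varepsilon\to0$, and use Jensen's inequality. For almost every $l$ with $\alpha(l)>0$ this gives $P\geq n\alpha^{1-1/n}\exp(e/n)$. Therefore
\[\varrho P\geq n\alpha\exp\left(\frac{e-\log j'}n\right)\geq\alpha\,(n+e-\log j').\]
Also $\log j'\leq\log(j/l)+lj'/j-1=(l\log(j/l))'$. Integrating in $l$, we obtain
\begin{equation}\label{eq:transport}
\int a\,\varrho(F)\abs{\nabla F}\geq\int aF\left(n+\log\frac{aF}{k_0(\varrho(F))}\right).
\end{equation}

The function $c=T\phi/k$ is increasing, and the derivative of $\log k$ with respect to $\rho^2/2$ is $-c$. Hence $\log k(\varrho)\leq\log k(\rho)-c(\rho)(\varrho^2-\rho^2)/2$. Moreover $\nabla\log F=\xi-c\rho\nabla\rho$ and $\varrho\abs{\nabla\log F}\leq c\varrho^2/2+\abs{\nabla\log F}^2/2c$. Together these give
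\[\varrho\abs{\nabla\log F}+\log\frac{k(\varrho)}{k(\rho)}\leq c\rho^2-\rho\nabla\rho\cdot\xi+\frac{\abs\xi^2}{2c}.\]
Substituting into \eqref{eq:transport} and multiplying by $Z$ yields
\[\int ab\left(k^*-k\rho\nabla\rho\cdot\xi+\frac{k^2}{2T\phi}\abs\xi^2\right)\geq\Ent_k(ab)(x).\]
The lemma now follows from \eqref{eq:G}.
\end{proof}

\section{Comparison with the unit ball}\label{sec:window}

In this section and the next we assume that
\begin{equation}\label{eq:hyp}
V_1(\tM)\leq\omega_n,\qquad\text{that is,}\qquad K_11\leq1.
\end{equation}
Let $A=K_1a$. This function is continuous, and $\int_MA=\E(K_11)\leq1$. It is positive almost everywhere on $\{a>0\}$, and we read $a/A$ as zero where $a=0$. On any ball $U\subset\tM$ of radius $\frac12$ we have $A\geq\int_Ua$, so $a/A$ is integrable on $M$. In particular $\E\abs{\log A}<\infty$. We also have $\E\abs{\log a}<\infty$, since $a\in L^{n/(n-1)}$.

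Put $u_\sigma=\sqrt{K_\sigma1}-1$ and $u_H=\sqrt{H1}-1$. Our two measures of nonflatness are
\begin{align*}
\delta&=2-2\int_M\sqrt{aA}=\int_M(\sqrt A-\sqrt a)^2+\left(1-\int_MA\right),\\
\cY&=\int_0^1\sigma^{n+1}\,\E u_\sigma^2\,d\sigma.
\end{align*}
Both are finite. From \eqref{eq:hyp} and the convexity of $(\sqrt t-1)^2$, respectively, we get
\begin{equation}\label{eq:u}
\E u_1^2\leq\E(1-K_11)\leq\delta,\qquad\E u_H^2\leq(n+2)\cY.
\end{equation}

\begin{lemma}\label{lem:window}
For each $L\geq L_0$ there is a constant $C_L$ such that the following hold whenever $n$ is sufficiently large in terms of $L$.
\begin{enumerate}[(a)]
\item At the parameter $z=L$, we have $\displaystyle\E\frac{\bG a}A-1\leq\frac{C_L}{\sqrt n}\,\delta-\frac\cY2$.
\item There is a function $\theta$ on $M$ with $\abs\theta\leq1$, $Ha\leq(1+\theta)A$, and $\E(\theta+\theta^2)\leq\delta$. Moreover $\E u_H\leq2\delta$.
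\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, $C$ denotes constants that depend only on $L$.

\smallskip\noindent\emph{Step 1: concentric balls.}
Fix $x$, and let $v=K_\sigma1(x)\leq\sigma^{-n}$ and $\alpha(\sigma)=\int_{B(x,\sigma)}a$. By \eqref{eq:sobolev} and H\"older's inequality, $\sigma\alpha'\geq n\alpha v^{-1/n}$ for almost every $\sigma$. The quantity $n(1-v^{-1/n})$ is at most
\[\ell_\sigma=\min\bigl\{n(1-\sigma),\ \max\{\log v,-2\}\bigr\}.\]
Integrating from $\sigma$ to $1$ gives
\begin{equation}\label{eq:zeta}
K_\sigma a\leq e^{\zeta_\sigma}A,\qquad\text{where }\zeta_\sigma=\int_\sigma^1\ell_\tau\frac{d\tau}\tau.
\end{equation}
Note that $\ell_\sigma\leq2u_\sigma$, that $\ell_\sigma^2+\ell_\sigma^4\leq Cu_\sigma^2$, and that
\[e^{\zeta_\sigma}\leq R_\sigma:=\sigma^{-n}e^{-n(1-\sigma)}.\]

We drop the subscript $\sigma$ when there is no ambiguity. Let $\Pi=e^\zeta+e^{-\zeta}-2$ and $\Delta=\sqrt A-\sqrt a$. We have $e^\zeta-1\leq\zeta+\Pi$ and $2(e^\zeta-1)\sqrt a\,\Delta\leq\Pi a+e^\zeta\Delta^2$. Since $A=a+2\sqrt a\,\Delta+\Delta^2$, it follows that
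\[\E(2u+u^2)=\int_MK_\sigma a-1\leq\int_M(e^\zeta-1)A\leq\E\zeta+2\E\Pi+2R\delta.\]
Hence
\begin{equation}\label{eq:ell}
\E(\ell-\zeta)\leq-\E u^2+2\E\Pi+2R\delta.
\end{equation}

\smallskip\noindent\emph{Step 2: the radial densities.}
Each of the kernels $\bG$ (at $z=L$) and $H$ has the form $\int_0^1\lambda(\sigma)K_\sigma\,d\sigma$, where $\lambda=\sigma^{n+1}\beta(\sigma)$ is a probability density and $\beta$ is nonincreasing. For $\bG$ we have $\beta=Tk/\mass G$, and for $H$ we have $\beta=n+2$. Let $\sigma_0=1-(2L+3)/\sqrt n$. For large $n$, in both cases,
\[-\beta'\leq(n-\sqrt n)\beta\ \text{ on }(0,\sigma_0],\qquad\lambda(\sigma_0)\leq4\sqrt n.\]
For $H$ this is clear. For $\bG$ we use $-k'/k=T\sigma/(1-\kappa/\phi)$, together with the bounds $T\sigma\leq n-2\sqrt n$, $\kappa/\phi\leq e^{-\sqrt n}$, and $\sigma^n\phi\leq n^{-1/2}$ on $(0,\sigma_0]$.

Put $\Lambda(\tau)=\int_0^\tau\lambda\,d\sigma/\sigma$ and $m=\sqrt n/2$. Since $\beta$ is nonincreasing, we have
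\[\lambda\leq(n+1)\Lambda,\qquad\Lambda(\sigma)\geq\sigma^{n+1}\Lambda(1)\geq\sigma^{n+1}.\]
On $(0,\sigma_0]$, the functions $\sigma^{-2m}\lambda$ and $e^{-\sqrt n\sigma}\lambda R$ are nondecreasing, and the first of these facts gives $\sigma\Lambda'=\lambda\geq2m\Lambda$. On $[\sigma_0,1]$, the functions $R$, $\Lambda$, and $\sigma^{-2m}$ are at most $C$. Treating the two intervals separately, we obtain
\begin{gather}
\Lambda(\sigma)\leq C(\sigma/\tau)^{2m}\Lambda(\tau)\quad\text{for }\sigma\leq\tau\leq1,\label{eq:P1}\\
\int_0^\tau(\lambda+\Lambda)R\,d\sigma\leq Cn\,\tau\Lambda(\tau)R_\tau,\qquad\int_0^1\Lambda R\,d\sigma\leq\frac C{\sqrt n}.\label{eq:P2}
\end{gather}
Integration by parts and \eqref{eq:P1} also give
\begin{equation}\label{eq:P3}
\int_0^\tau(\lambda+\Lambda)(\tau/\sigma)^m\,d\sigma\leq C\tau\Lambda(\tau).
\end{equation}

\smallskip\noindent\emph{Step 3: a Hardy inequality.}
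We claim that at every $x$,
\begin{equation}\label{eq:hardy}
\int_0^1(\lambda+\Lambda)\Pi\,d\sigma\leq\frac C{\sqrt n}\int_0^1\Lambda u^2\,d\sigma.
\end{equation}
For $p=2$ and $p=4$, H\"older's inequality and $\ell^p\leq Cu^2$ give
\begin{equation}\label{eq:holder}
\abs{\zeta_\sigma}^p\leq Cm^{1-p}\int_\sigma^1u_\tau^2\,(\tau/\sigma)^m\,\frac{d\tau}\tau.
\end{equation}
Let $\sigma_1$ be the largest $\sigma$ with $\abs{\zeta_\sigma}=1$, or $0$ if there is none. For $\sigma>\sigma_1$ we have $\Pi\leq2\zeta^2$, so this range is handled by \eqref{eq:holder} with $p=2$, Fubini's theorem, and \eqref{eq:P3}.

For $\sigma<\sigma_1$, the bounds $-2\leq\ell_\tau\leq n(1-\tau)$ give
\[\Pi_\sigma\leq e\bigl(R_\sigma/R_{\sigma_1}+(\sigma_1/\sigma)^2\bigr)\leq CR_\sigma/R_{\sigma_1}.\]
By \eqref{eq:P2}, this range contributes at most $Cn\,\sigma_1\Lambda(\sigma_1)$. By \eqref{eq:holder} at $\sigma_1$ with $p=4$, and by \eqref{eq:P1}, we have $\sigma_1\Lambda(\sigma_1)\leq Cn^{-3/2}\int\Lambda u^2$. This proves \eqref{eq:hardy}.

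\smallskip\noindent\emph{Step 4: conclusion.}
Let $\theta=\int\lambda(e^\zeta-1)\,d\sigma$. We have $\theta\leq\int\lambda(\zeta+\Pi)$, and integration by parts gives $\int\lambda\zeta=\int\Lambda(\ell-\zeta)$. By \eqref{eq:ell}, \eqref{eq:P2}, and \eqref{eq:hardy}, for large $n$,
\[\E\left(\theta+2\int\lambda\Pi\right)\leq\frac C{\sqrt n}\,\delta-\left(1-\frac C{\sqrt n}\right)\int\Lambda\,\E u^2\leq\frac C{\sqrt n}\,\delta-\frac\cY2.\]
For the kernel $\bG$, this and \eqref{eq:zeta} prove (a).

For the kernel $H$ we have $\int\lambda R\leq2$. Thus $\abs\theta\leq1$, and the Cauchy--Schwarz inequality gives $\theta^2\leq\int\lambda\Pi\cdot\int\lambda e^\zeta\leq2\int\lambda\Pi$. So $\E(\theta+\theta^2)\leq\delta$. Finally,
\[2\E u_H\leq\int_MHa-1\leq\int_M\theta A\leq\E(\theta+\theta^2)+2\int_M\Delta^2\leq3\delta.\qedhere\]
\end{proof}

\section{Main proof}\label{sec:main}

The remaining ingredient is a lower bound for the quantity in Lemma~\ref{lem:window}(a).

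\begin{theorem}\label{thm:estimate}
There is an absolute constant $L\geq L_0$ with the following property. If $n\geq\max\{100,L^2\}$ and \eqref{eq:hyp} holds, then at the parameter $z=L$ we have
\[s\mass G\left(\E\frac{\bG a}A-1\right)\geq\frac{\delta-\cY}{16}.\]
\end{theorem}

We first deduce the main theorem from it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By scaling we may take $r=1$. Flat manifolds have $V_1(\tM)=\omega_n$, so it suffices to show that \eqref{eq:hyp} forces $M$ to be flat. At $z=L$ we have $\frac14\leq s\mass G\leq1$. Theorem~\ref{thm:estimate} and Lemma~\ref{lem:window}(a) give
\[\frac{\delta-\cY}{16}\leq\frac{C_L}{\sqrt n}\,\delta-\frac\cY8.\]
Hence $\delta=\cY=0$ once $n$ exceeds an absolute constant.

Since $\delta=0$, the weight $a$ agrees almost everywhere with the continuous function $A$, and $A=K_1A$. If $A$ attains its maximum at $x$, then \eqref{eq:hyp} shows that $A$ is constant on $B(x,1)$. So $a$ is constant, and \eqref{eq:sobolev} says that $\tM$ satisfies the Euclidean isoperimetric inequality. Since $\cY=0$, every ball of radius $\sigma\leq1$ has volume $\omega_n\sigma^n$. Small balls therefore attain equality in the isoperimetric inequality, and by first variation their boundaries have mean curvature $(n-1)/\sigma$.

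In general the mean curvature of a small geodesic sphere in the direction $\nu$ is $(n-1)/\sigma-\frac13\mathrm{Ric}(\nu,\nu)\sigma+O(\sigma^2)$. Thus the Ricci curvature vanishes, and the equality case of Bishop's inequality shows that $M$ is flat.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
In this proof, $C$ denotes absolute constants. Let $s_1\geq\frac12$ be the value of $s$ at which $z=L$, and consider $0<s\leq s_1$. Put
\[B=e^{10(1/s-1)}=e^{10z/\sqrt n},\qquad\gamma=\frac1{B-1},\]
so that
\begin{equation}\label{eq:gamma}
s\gamma'=\gamma(1+\gamma)(10+\log B).
\end{equation}
Let $\chi(b)=b-1-\log b$. For $0<b\leq B$ we have the elementary inequalities
\begin{equation}\label{eq:chi}
(b-1)^2\leq2B\chi(b),\qquad(b-1)\log b\leq(2+\log B)\chi(b).
\end{equation}

\smallskip\noindent\emph{Step 1: rescaling the kernel.}
For positive functions $b_1,b_2$ on $M$ with bounded logarithms, write
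\[[J]=\E\frac{b_1\,J(ab_2)}A,\qquad\cX=\E\chi(b_1)+\E\chi(b_2),\]
and define
\[\cG(s)=\inf_{b_1,b_2}\Bigl([\bG]-1-\E\log b_1-\E\log b_2+\gamma\cX\Bigr),\qquad\cF(s)=s\mass G\,\cG(s).\]
The choice $b_1=b_2=1$ shows that it suffices to prove $\cF(s_1)\geq(\delta-\cY)/16$.

With one of the two functions fixed, the best choice of the other is
\begin{equation}\label{eq:best}
b_i=\frac{1+\gamma}{\gamma+m_i},\qquad\text{where}\quad m_1=\frac{\bG(ab_2)}A,\quad m_2=\bG\left(\frac{ab_1}A\right).
\end{equation}
After making this replacement for $b_1$, then $b_2$, then $b_1$ again, both functions lie between a positive constant and $B$. The constant is locally uniform in $s$. On the set of such pairs, the functional is convex and continuous as a function of $(\log b_1,\log b_2)\in L^2(a\,dx)^2$. So the infimum is attained, and $\cG$ is locally Lipschitz. Wherever $\cG$ is differentiable, its derivative can be computed with a minimizer held fixed.

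From now on $(b_1,b_2)$ is a minimizer. It satisfies \eqref{eq:best} almost everywhere on $\{a>0\}$, and we use that formula to define $b_2$ on all of $M$. Then $b_2$ is Lipschitz, because $\bG$ is Lipschitz and $a/A$ is integrable. The density
\[\pi(x,y)=b_1(x)b_2(y)\frac{a(x)a(y)}{A(x)}\,\bG(d(x,y))\]
has marginals $p_1a$ and $p_2a$, where
\[p_i=b_im_i=1-\gamma(b_i-1),\qquad\E p_1=\E p_2=[\bG].\]
Let $P=1+\E(b_1-1)+\E(b_2-1)$, so that $[\bG]-\cG=P-(1+\gamma)\cX$. By \eqref{eq:flow}, for almost every $s$,
\begin{equation}\label{eq:F1}
\begin{split}
\cF'={}&\mass G(\cG+s\gamma'\cX)+[k^*]\\
&-T\kappa([K_1]-P)-N\eta([H]-P)-w(1+\gamma)\cX.
\end{split}
\end{equation}

\smallskip\noindent\emph{Step 2: the entropy inequality.}
Apply Lemma~\ref{lem:entropy} with $b=b_2$, multiply by $ab_1/A$, and integrate over $x\in M$. Since $\nabla m_2=-(\gamma+m_2)\xi$, the terms involving $\xi$ add up to
\[\frac{\mass G}T\,\E\Bigl(b_2\bigl(\nabla m_2\cdot\xi+m_2\abs\xi^2\bigr)\Bigr)\leq0.\]
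Thus $[k^*]\geq\E\bigl(b_1\Ent_k(ab_2)/A\bigr)$. Since $k=\mass G\bG+\eta H$, the log-sum inequality gives $\Ent_k\geq\mass G\Ent_{\bG}+\eta\Ent_H$. Jensen's inequality gives $\Ent_Hf\geq-Hf\cdot\log(H1)\geq-2u_HHf$. Define
\[\cE=\E\frac{b_1\Ent_{\bG}(ab_2)}A,\qquad Q_{K_1}=[K_1],\qquad Q_H=\E\left(\Bigl(1+\frac{2u_H}N\Bigr)\frac{b_1H(ab_2)}A\right).\]
Then \eqref{eq:F1} implies
\begin{equation}\label{eq:F2}
\begin{split}
\cF'\geq{}&\mass G(\cG+\cE+s\gamma'\cX)\\
&-T\kappa(Q_{K_1}-P)-N\eta(Q_H-P)-w(1+\gamma)\cX.
\end{split}
\end{equation}

\smallskip\noindent\emph{Step 3: the main term.}
We show that
\begin{equation}\label{eq:mainterm}
\cG+\cE+s\gamma'\cX\geq\frac\delta2+5\gamma(1+\gamma)\cX.
\end{equation}
We have $\cE=\E\bigl(p_2\log(ab_2)-p_1\log(Am_1)\bigr)$, and therefore
\begin{align*}
\cG+\cE={}&\gamma\cX+\sum_i\E\bigl((p_i-1)\log b_i\bigr)+\E(p_1-1-p_1\log p_1)\\
&+\E(p_2\log a-p_1\log A).
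\end{align*}
By \eqref{eq:chi}, the sum over $i$ is at least $-\gamma(2+\log B)\cX$. The next term is at least $-\E(p_1-1)^2=-\gamma^2\E(b_1-1)^2$.

For the last term we exchange $x$ and $y$. The densities $\pi(x,y)$ and $\pi(y,x)$ have equal mass, and their ratio is $f(x)/f(y)$ with $f=b_1/(b_2A)$. Their relative entropy is nonnegative, which says that $\E((p_1-p_2)\log f)\geq0$. But $(p_1-p_2)\log(b_1/b_2)\leq0$ pointwise, so $\E(p_1\log A)\leq\E(p_2\log A)$. The function $t=1-\sqrt{A/a}$ satisfies $\log(a/A)\geq2t$, $2\E t=\delta$, and $\E t^2\leq\delta$. Hence
\[\E(p_2\log a-p_1\log A)\geq2\E(p_2t)=\delta-2\gamma\E\bigl((b_2-1)t\bigr)\geq\frac\delta2-2\gamma^2\E(b_2-1)^2.\]
Using \eqref{eq:chi} and $\gamma B=1+\gamma$, we arrive at $\cG+\cE\geq\delta/2-\gamma(5+4\gamma+\log B)\cX$. Now \eqref{eq:mainterm} follows from \eqref{eq:gamma}.

\smallskip\noindent\emph{Step 4: the truncation errors.}
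Let $J$ be $K_1$ or $H$, and let $u=\sqrt{J1}-1$. We show that
\begin{equation}\label{eq:error}
Q_J-P\leq CB^3\left((1+\gamma)\cX+\delta+\frac{\E u^2}\gamma\right).
\end{equation}
Write $Q_J=\E(\beta\,J(ab_2)/A)$, where $\beta=b_1$ for $K_1$ and $\beta=b_1(1+2u/N)$ for $H$. In both cases $\beta\geq0$. Let $\theta=0$ for $K_1$, and take $\theta$ from Lemma~\ref{lem:window}(b) for $H$. The statement of that part does not involve $L$, so it holds for all $n$ above an absolute constant, and we take $L^2$ larger than this constant.

Put $\psi=\sqrt{\beta a/A}$. For all $x$ and $y$,
\[\psi(x)^2\,(b_2(y)-1)\leq b_2(y)(b_2(y)-1)+B(\psi(x)-1)^2.\]
Integrating against $a(y)J(d(x,y))$ and using $Ja\leq(1+\theta)A\leq2A$, we get
\[Q_J\leq\E\bigl(\beta(1+\theta)\bigr)+\E\bigl(b_2(b_2-1)(1+u)^2\bigr)+2B\int_M(\sqrt{\beta a}-\sqrt A)^2.\]
We bound the three terms separately, using $b_2-1\leq1/\gamma$ for the second:
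\begin{align*}
\E\bigl(\beta(1+\theta)\bigr)&\leq\E\beta+\E(\beta-1)^2+\delta,\\
\E\bigl(b_2(b_2-1)(1+u)^2\bigr)&\leq\E(b_2-1)+(1+\gamma B^2)\E(b_2-1)^2+\frac{1+B}\gamma\E u^2,\\
\int_M(\sqrt{\beta a}-\sqrt A)^2&\leq2\E(\beta-1)^2+2\delta.
\end{align*}
Together with \eqref{eq:chi}, these prove \eqref{eq:error} for $K_1$. For $H$, the bound $\E u\leq2\delta$ gives in addition
\begin{align*}
\E\beta&\leq\E b_1+2\delta+\E(b_1-1)^2+N^{-2}\E u^2,\\
\E(\beta-1)^2&\leq2\E(b_1-1)^2+8B^2N^{-2}\E u^2.
\end{align*}
Since $N^2\geq n\geq\gamma$, this proves \eqref{eq:error} for $H$ as well.

\smallskip\noindent\emph{Step 5: the initial value.}
We show that $\liminf_{s\to0}\cF(s)\geq0$. As $s\to0$, the kernels $\bG$ form an approximate identity on $M$, so $c_s=\max_M\bG1$ tends to $1$. The symmetric density
\[\pi_0(x,y)=c_s^{-1}\min\{a(x),a(y)\}\,\bG(d(x,y))\]
has both marginals equal to $p_0a$, for some $p_0\leq1$. Approximating $a$ in $L^1$ by continuous functions shows that $\E p_0\to1$. On $\{\pi_0>0\}$ we have $\pi/\pi_0\geq c_sb_1(x)b_2(y)a(x)/A(x)$. Also $\E(p_0\log(a/A))\geq-\int_MA\geq-1$. Consequently
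\[[\bG]\geq\iint\pi_0\log\frac\pi{\pi_0}\geq\E(p_0\log b_1)+\E(p_0\log b_2)-1-\abs{\log c_s}.\]
It follows that $\cG\geq-2-\abs{\log c_s}-2(1-\E p_0)\log B$. Since $s\log B\leq10$, the claim follows.

\smallskip\noindent\emph{Step 6: integration.}
Insert \eqref{eq:mainterm}, \eqref{eq:error}, and \eqref{eq:u} into \eqref{eq:F2}. Using $\mass G\geq\frac12$ and $1/\gamma\leq B$, we obtain
\[\cF'\geq\frac\delta4+2\gamma(1+\gamma)\cX-CB^4w\bigl((1+\gamma)\cX+\delta\bigr)-CB^3\,\frac{nN\eta}\gamma\,\cY.\]
We have $B\leq e^z$ and $1/\gamma\leq10zB/\sqrt n$. By \eqref{eq:sizes}, there is a function $\varepsilon(z)=C'z^5e^{5z-z^2/2}$, with $C'$ absolute, such that
\[CB^4w\leq\gamma\,\varepsilon(z),\qquad CB^4w\leq\sqrt n\,\varepsilon(z),\qquad CB^3\frac{nN\eta}\gamma\leq\sqrt n\,\varepsilon(z).\]
Choose $L$ so large that $\varepsilon\leq1$ on $[L,\infty)$ and $\int_L^\infty\varepsilon\leq\frac1{16}$. Then the terms involving $\cX$ have nonnegative sum, and
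\[\cF'\geq\frac\delta4-\sqrt n\,\varepsilon(z)(\delta+\cY).\]
Integrating over $(0,s_1]$, and using Step 5 and $\abs{ds}\leq\abs{dz}/\sqrt n$, we conclude that
\[\cF(s_1)\geq\frac\delta8-\frac{\delta+\cY}{16}=\frac{\delta-\cY}{16}.\qedhere\]
\end{proof}

\section{Open questions}\label{sec:open}

The threshold $n_0$ is effective, but we have not computed it, and the value given by this proof is very large. Large dimension enters because a Gaussian then lives on a thin shell, so that only a short range of radii separates it from the unit ball.

\begin{question}
Does Conjecture~\ref{conj:geroch} hold for $3\leq n<n_0$?
\end{question}

Enlargeability is used only to construct the weight. An affirmative answer to the next question would therefore give the sharp constant in Theorem~\ref{thm:guth} for $n\geq n_0$.

\begin{question}
Does Lemma~\ref{lem:weight} hold for every closed aspherical manifold?
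\end{question}

For a hyperbolic manifold with an arbitrary metric, Theorem~\ref{thm:main} compares balls with Euclidean balls and needs no assumption on the total volume. It does not prove Guth's sharp comparison with $\mathbb H^n$. To approach that comparison by the present method, one would first want the following analogue of Lemma~\ref{lem:weight}. For $n=2$ it is a consequence of uniformization.

\begin{question}
Let $M$ be a closed manifold that admits a hyperbolic metric. Does every conformal class on $M$ contain a possibly degenerate metric, of at least hyperbolic volume, whose universal cover satisfies the isoperimetric inequality of $\mathbb H^n$?
\end{question}

\end{document}
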